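# Entropy of the Hénon family at the first bifurcation: a dichotomy at dimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how topological entropy varies in smooth one-parameter families of dissipative surface diffeomorphisms, without assuming uniform hyperbolicity or genericity. Consider a map whose measure of maximal entropy is unique and mixing. Near such a map, entropy is a singular function of the parameter if this measure has dimension less than one. It is absolutely continuous if the dimension is greater than one and the map is nonlinear. The second case applies to the strongly dissipative Hénon family, on a full neighborhood of its first bifurcation parameter.

## 1. Introduction

When a horseshoe is destroyed by homoclinic tangencies, its entropy is lost little by little. On which set of parameters does the loss take place? The model case is the Hénon family
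$$f_a(x,y)=(1-ax^2+\sqrt b\,y,\ \pm\sqrt b\,x),\qquad 0<b\ll1. \tag{1}$$
There is a parameter $a^*$ near $2$ such that $f_a$ is a hyperbolic horseshoe for $a>a^*$, has a quadratic tangency for $a=a^*$, and has entropy less than $\log 2$ for $a<a^*$ [BS, CLR]. Senti and Takahasi [ST] coded $f_{a^*}$ by the full shift and constructed equilibrium measures for it. Just below $a^*$ there is no such description. One finds Newhouse intervals, strange attractors, and orbits being both created and annihilated [PT, MV, KKY]. The entropy is nevertheless continuous [Ka, Yo, Ne]. We prove that it is absolutely continuous near $a^*$, with no parameter excluded. By contrast, for $b=0$ most values of the entropy are taken on a set of parameters of dimension less than one [DM].

A second motivation is the role of dimension in bifurcation theory. In a generic unfolding of a tangency of a horseshoe, hyperbolic parameters have full density if the horseshoe has dimension less than one [PT]. Tangencies have positive density if the dimension exceeds one [PY, MY]. These results are asymptotic at a single parameter. Ruelle [Ru] has proposed that large dimension should also restore differentiable dependence on parameters in the presence of tangencies. We show that, for entropy, dimension one is the threshold on whole parameter intervals and in every family.

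Our setting is as follows. Let $D\subset\mathbb R^2$ be a closed disc. Let $f_a:D\to\operatorname{int}D$ be embeddings, $C^\infty$ in $(a,z)$, with $|\det Df_a|\le\beta<1$. Write $h(a)$ for the topological entropy, and put $f=f_0$, $h_0=h(0)$. We assume throughout:

**(M)** $h_0>0$, and $f$ has a unique measure of maximal entropy $\mu$, which is mixing.

Let $\lambda>0>-\sigma$ be the Lyapunov exponents of $\mu$, so that $\sigma>\lambda$. By [Yg] its dimension is
$$d=d_u+d_s,\qquad d_u=h_0/\lambda,\quad d_s=h_0/\sigma .$$

Let $Q$ be a saddle of period $q$ homoclinically related to $\mu$. Take smooth coordinates near $Q$ in which
$$f^q(x,y)=\big(\Lambda_Qx(1+yg_1(x,y)),\ yg_2(x,y)\big),\qquad|\Lambda_Q|>1 .$$
Extend $s\mapsto(s,0)$ to the linearizing parametrization $\phi$ of $W^u(Q)$. At a transverse homoclinic point $\phi(s_0)$, write $f^{qj}\phi=(x_j,y_j)$ for large $j$. One more iterate changes $x_j''/x_j'$ at $s_0$ by $O(|y_j'|+|y_jx_j'|)$. This is summable because $Q$ contracts area. We call $f$ *nonlinear* if $\lim_j (x_j''/x_j')(s_0)\ne0$ for some such $Q$ and $s_0$.

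**Theorem.** *Assume* (M).

(a) *If $d<d'<1$, there are a neighborhood $J$ of $0$ and a set $P\subset J$ with $\dim_HP\le d'$ such that $h(J\setminus P)$ has Lebesgue measure zero. Moreover $h'=0$ almost everywhere in $J$.*

(b) *If $d>1$ and $f$ is nonlinear, then $h$ is absolutely continuous on a neighborhood of $0$, and $h'\in L^p$ there for some $p>1$.*

**Corollary.** *For every small $b>0$, the entropy of the family* (1) *is absolutely continuous on a neighborhood of $a^*$. Its derivative is positive on a set of positive measure in every interval $(a^*-\varepsilon,a^*)$.*

Apart from smoothness and dissipation, the hypotheses concern only the map $f$. The family may have tangencies of any order, unfolding at any speed. The theorem says nothing about $d=1$. We do not know whether nonlinearity can be dropped; convolutions of self-similar measures can be singular above dimension one [NPS].

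Several earlier ideas are essential here. That stretches without expansion carry no entropy comes from Buzzi, Crovisier and Sarig [BCS] and Burguet [Bu]. Our operator on curves is in the spirit of Baladi and Demers [BaD]. The uniformly hyperbolic counterpart of (b) is the absolute continuity of convolutions of nonlinear self-conformal measures, proved by Algom, Rodriguez Hertz and Wang [ARW]; see also Jin and Sahlsten [JS]. Like them, we estimate high frequencies in $L^1$ by averaging over small cylinders. Our use of the sum-product phenomenon follows Bourgain and Dyatlov [BD].

The main difficulty is that the stable and unstable laminations move with $a$ and contain tangencies at all scales. We therefore exclude itineraries instead of parameters. For all but an exponentially small fraction of itineraries, a tangency occurs at just one place along the orbit, and it unfolds transversally (Proposition 4.2 and Lemma 4.3). The variation of entropy then becomes a superposition of convolutions of two measures, of dimensions $d_u$ and $d_s$.

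In Sect. 2 we collect estimates on the dynamics. In Sect. 3 we express the entropy, with an exponentially small error, through lengths of curves. Sect. 4 describes typical tangencies, and Sect. 5 the distribution of multipliers. The theorem is proved in Sect. 6 and the corollary in the Appendix.

## 2. The dynamics

In Sects. 2.1 and 2.2 we count orbits. In Sects. 2.3 and 2.4 we describe the hyperbolic structure along typical ones. The letters $C$ and $c$ denote large and small positive constants, and $C_0$ satisfies $\|Df_a^{\pm1}\|\le e^{C_0}$. We extend the $f_a$ to diffeomorphisms of the plane, but count only orbits in $D$. Integer parts are omitted.

### 2.1. Reparametrizations

We allow orbits $z_{t+1}=f_{a_t}(z_t)$ with $a_t=a$ on a prescribed set of times and $a_t=0$ otherwise. We still write $Df^k$ for the derivative of $k$ steps. For a time interval $I$, the tuples $(a,(z_t)_{t\in I})$ form a 3-manifold. Its tangent vectors $(\dot a,(\dot z_t))$ are called *variations*.

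A *chart* over $I$ is a $C^r$ map from a cube of dimension $q\le3$ into this manifold, each of whose components has derivatives of orders $1,\dots,r$ bounded by $1$. The *size* of a set of orbits is the number of Bowen balls of a small radius $\rho$ needed to cover it. For any $\varepsilon,\rho>0$, the orbits of length $k$ for all $a$ near $0$ together have size at most $Ce^{(h_0+\varepsilon)k}$. We use Yomdin's theorem [Yo, Gr] in the following form.

**(Y)** Given $\varepsilon>0$, let $r$ be large and $\rho$ small. Consider the part of a chart whose next (or previous) $k$ steps lie in one Bowen ball. It is covered by $Ce^{\varepsilon k}$ charts over the longer interval. These are obtained by composing with contractions, which are affine if $q=1$.

**Lemma 2.1.**

(a) *Let $g$ be a map on a cube of dimension $q\le3$ with derivatives of orders $1,\dots,r$ bounded by $1$, and let $0<\eta<1$. Then $\{\|Dg\|\le\eta\}$ is covered by $C_r\eta^{-q/(r-1)}$ $C^r$-bounded contractions $\psi$ for which these derivatives of $g\circ\psi$ are at most $\eta$. If $q=1$, they can be taken affine with disjoint interiors. If $g$ is real-valued, it maps this set into $C_r\eta^{-q/(r-1)}$ intervals of length $\eta$.*

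(b) *Let $r$ be large. The points of a chart at which the next (or previous) $k$ components all have derivative at most $K\ge1$ are covered by $CK^qe^{\varepsilon k}$ charts over the longer interval.*

*Proof.* (a) Subdivide into cubes of side $\eta^{1/(r-1)}$. On each cube, after rescaling, $Dg$ is $C\eta$-close in $C^{r-1}$ to a polynomial $P$ of degree less than $r$. Apply the algebraic lemma [Gr] to the graph of $P/\eta$ over $\{|P|\le C\eta\}$. For $q=1$ this set is a bounded union of intervals, and Markov's inequality suffices.

(b) Take $\eta=e^{-Ck_0}$, with $C$ independent of $r$, so that $k_0$ steps send a map with derivatives at most $\eta$ to one with derivatives at most $C_r$. Subdivide once by the factor $K/\eta$. Then apply (a) to $(a,z_t)$ every $k_0$ steps. Each application multiplies the number of charts by $C_re^{Cqk_0/(r-1)}$. This is at most $e^{\varepsilon k_0}$ if $r$ and then $k_0$ are large. ∎

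### 2.2. Typical orbits

An orbit together with an iterated tangent line is a *lifted orbit*. Let $\hat\mu$ and $\hat\mu^s$ be the lifts of $\mu$ to the unstable and stable directions. Let $\Gamma$ be the set of $C^r$ curves $[0,1]\to D$ with derivatives of orders $1,\dots,r$ bounded by $1$.

**Lemma 2.2.** *Let $\mathcal U$ be a neighborhood of $\hat\mu$ and let $\theta>0$. There is $c>0$ such that, for large $r$, any $\rho$, any fixed $a$ near $0$ and large $k$, the following sets have size at most $e^{(h_0-c)k}$:*

(a) *for $\gamma\in\Gamma$, the points of $\gamma$ whose tangent has empirical measure of length $k$ outside $\mathcal U$;*

(b) *the points of $D$ where $\big|\log\|Df^k\|-\lambda k\big|>\theta k$ or $\big|\log|\det Df^k|-(\lambda-\sigma)k\big|>\theta k$.*

*Proof.* Orbits whose empirical measure is outside a given neighborhood $\mathcal V$ of $\mu$ satisfy such a bound. This follows from Misiurewicz's proof of the variational principle, upper semicontinuity of entropy [Ne], and (M). We discard these orbits. This takes care of the determinant.

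Every invariant lift of $\mu$ is a convex combination of $\hat\mu$ and $\hat\mu^s$. Choose $K$ so that $\sup_j\|Df^j|E\|<K$ with $\hat\mu^s$-probability greater than $1/2$. By compactness there is $u=u(\mathcal U)>0$ with the following property for every $L$, once $\mathcal V$ is small. If the lifted empirical measure is outside $\mathcal U$, then at least $uk$ times $t$ satisfy $\|Df^j|E_t\|\le K$ for all $j\le L$.

Some residue class modulo $L$ therefore gives $uk/L$ disjoint such blocks. There are at most $L2^{k/L+1}$ patterns of blocks. Apply Lemma 2.1(b) on these blocks and (Y) on the others. With $\varepsilon=uh_0/4$ and $L$ large, this gives at most $e^{(h_0-uh_0/2)k}$ charts, which proves (a).

For (b), choose at each point a line $E$ making an angle at least $c/k$ with the most contracted direction of $Df^t$, for all $t\le k$. Then $\|Df^k|E\|\ge c\|Df^k\|/k$. It suffices to count the points where $E$ has empirical measure outside a suitable $\mathcal U$. Use two-dimensional charts of $D$. At time $t$, the derivative of such a chart maps the unit ball to within $Ck\beta^{t/2}$ of $E_t$. Hence the argument for (a) applies to all blocks after time $\sqrt k$. ∎

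### 2.3. Regular branches

Fix $\varepsilon_0$ much smaller than $\lambda$ and $\sigma-\lambda$. Call a time $t$ of a lifted orbit *regular* if the following holds on every interval with endpoint $t$. If its length is $j$, the Birkhoff sums of $\log\|Df|E\|$ and $\log|\det Df|$ are within $K+\varepsilon_0j$ of $\lambda j$ and $(\lambda-\sigma)j$.

Choose $K$ so that the points regular with constant $K-1$ have positive $\hat\mu$-measure. Pick a point in the support of the restriction of $\hat\mu$ to them. Let $\mathbf B$ be a small parallelogram centered there, with horizontal and vertical axes along $E^u$ and $E^s$. A *return* is a regular time at which the lifted orbit is very close to this center. The graph transform in Lyapunov charts [Ka, BP] gives the following, uniformly for $a$ near $0$.

**(R1)** The orbit between two sufficiently distant returns lies in a *regular branch*: a vertical strip of $\mathbf B$ which an iterate maps onto a horizontal strip, preserving cones. Branches can be concatenated, and distinct branches of equal length have disjoint strips. Horizontal vectors grow at least like $ce^{\chi t}$, with bounded distortion. There is a $C^r$-bounded class $\mathcal G$ of horizontal graphs preserved by all branches. A branch of length $k$ contracts distances in $\mathcal G$ by $Ce^{-\chi k}$. Neither $\mathbf B$ nor $\chi>0$ depends on $r$.

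Since $\mu$ is mixing, $f$ has regular branches of every large length. Regularity up to a bounded range is implied by an open condition, and the maximal inequality controls longer ranges. This gives:

**(R2)** For every $l$ there is $\mathcal U$ with the following property. If a long lifted orbit is cut into $l$ equal parts, each with empirical measure in $\mathcal U$, then returns have density at least $c$ in each part.

For a parametrized horizontal graph, put $\Phi=\log|dx/ds|$, regarded as a function of the abscissa $x$. Let $\Phi^{\mathbf v}$ be the same function for its image by a branch $\mathbf v$. Consider two graphs at $C^2$-distance $\zeta$, with $\Phi_1',\Phi_2'$ bounded in $C^1$. Then
$$(\Phi_1^{\mathbf v}-\Phi_2^{\mathbf v})'(x)=\frac{dX}{dx}\,\big[(\Phi_1-\Phi_2)'(X)+O(\zeta)\big], \tag{2}$$
where $X$ is the initial abscissa of the point with final abscissa $x$. Indeed, step $t$ contributes the difference of a smooth function at the two tangent lines. The corresponding 2-jets differ by $\zeta$ times the contraction up to time $t$. They move at a speed given by the expansion up to time $t$. The product is $O(\zeta e^{-(\sigma-\lambda-C\varepsilon_0)t})$, which is summable.

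**Lemma 2.3.** *There is $c>0$ such that, for large $r$ and $k$, every $\gamma\in\Gamma$ is covered by $e^{(h_0-c)k}$ charts over $[0,k]$ together with* crossing arcs. *A crossing arc is an arc which some $f^t$, $t\le k$, maps onto the image of a graph of $\mathcal G$ by a regular branch of length at least $k/4$.*

*Proof.* Take $l$ large. By Lemma 2.1(b), discard the points with $|\gamma'|<e^{-k/l}$. By Lemma 2.2(a), discard those to which (R2) does not apply. Each remaining point has returns $t_1\le k/l$, $t_2$ near $k/2$, and $t_3$ near $k$.

At time $t_1$ the curve is a graph with bounded geometry at scale $e^{-Ck/l}$. The branch from $t_1$ to $t_2$ is exponentially narrower than this scale. So at time $t_2$ we obtain a graph of $\mathcal G$, and we apply to it the branch from $t_2$ to $t_3$. ∎

### 2.4. Good blocks

The following conventions are used in Sects. 4–6. Let $n$ be large, $\delta=e^{-n}$ and $m=\theta n$. The small constant $\theta$ is chosen last. All orbits have length $O(n)$. We write
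$$A\lesssim B\quad\text{if } A\le e^{Cm}B \text{ with } C \text{ independent of }\theta,$$
and $A\approx B$ if $A\lesssim B\lesssim A$.

We let $a$ range over an arbitrary sequence of intervals $J_n$ shrinking to $0$. We let $r\to\infty$ and $\rho\to0$ so slowly that the losses in Sect. 2.1 are $e^{o(n)}$. An estimate which holds for large $n$ for every such sequence, with the same exponents, holds for large $n$ on a fixed interval $J$. Otherwise its failures would define a shrinking sequence.

Call $z_t$ *good* if the norms and determinants of $Df^m(z_t)$, $Df^m(z_{t+m})$ and $Df^{2m}(z_t)$ are within a factor $e^{\theta m}$ of the values predicted by $\lambda$ and $\sigma$.

Suppose consecutive points $z_{im}$ are good. As in the avalanche principle [GS], take as horizontal axis the image of the most expanded direction of the previous block. Take as vertical axis the most contracted direction of the next block. Their angle is at least $e^{-C\theta m}$. In these frames $Df^m$ has diagonal entries of modulus $e^{(\lambda\pm C\theta)m}$ and $e^{-(\sigma\pm C\theta)m}$. Its off-diagonal entries are at most $e^{-(\sigma-C\theta)m}$.

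Rescale *boxes* of size $e^{-Cm}$ to unit size, and restrict $a$ to an interval of length $e^{-C'm}$. The nonlinear terms are then at most $e^{-3\sigma m}$ in any fixed $C^k$ norm. The boxes can be taken from a list of $\lesssim1$ boxes. A chain of boxes with maps of this form defines a *block branch*. The uniformly hyperbolic graph transform gives:

**(H)** A block branch of length $k$ expands horizontal curves by $\approx e^{\lambda k}$. It contracts their distances by $\approx e^{-\sigma k}$, and leaves their $C^2$-distances $\lesssim e^{-\sigma k}$, jointly in the parameter. The images have derivatives $\lesssim1$ of any fixed order. The symmetric statements hold for vertical curves, and (2) holds with error $\lesssim\zeta$.

For fixed $a$ there are $\lesssim e^{h_0k}$ block branches of length $k$. Indeed, each contributes length $\gtrsim1$ to the image of one of $\lesssim1$ segments.

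## 3. Growth of curves

In this section we prove the following approximation of entropy by finite-time quantities.

**Proposition 3.1.** *There are a smooth closed curve $\gamma\subset D$, a linear coordinate $x$, a neighborhood $J$ of $0$ and $c>0$ with the following property. For large $n'$, the total variation $L_M(a)$ of $x$ along $f^{n'}f_a^Mf^{n'}\gamma$ satisfies*
$$L_M(a)=e^{2h_0n'+Mh(a)}\big(G_{n'}(a)+O(e^{-cM})\big),\qquad a\in J .$$
*The functions $h$ and $\log G_{n'}$ are bounded and Hölder on $J$, uniformly in $n'$.*

### 3.1. An operator on curves

For a Lipschitz function $\varphi$ on the projective bundle, let $\varphi(\gamma)$ be its integral along $\gamma$ with respect to length. For a small $\alpha\le1/2$, put
$$|\varphi|=\sup_\Gamma|\varphi(\gamma)|,\qquad \|\varphi\|=|\varphi|+\sup_{\gamma\ne\tilde\gamma\in\Gamma}\frac{|\varphi(\gamma)-\varphi(\tilde\gamma)|}{\|\gamma-\tilde\gamma\|_\infty^\alpha}.$$
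Let $\mathcal B$ be the completion for $\|\cdot\|$. Its unit ball is totally bounded for $|\cdot|$, by the Arzelà–Ascoli theorem. Define $\mathcal L_a\varphi(\gamma)=\varphi(f_a\gamma)$. Then
$$|\mathcal L_a^k|\le Ce^{(h_0+\varepsilon)k},\qquad |(\mathcal L_a-\mathcal L_{a'})\varphi|\le C|a-a'|^\alpha\|\varphi\| .$$

**Lemma 3.2.** *There are $\alpha,c>0$ such that, for every large $r$, some $k$ satisfies*
$$\|\mathcal L_a^k\varphi\|\le e^{(h_0-c)k}\|\varphi\|+C|\varphi|\qquad\text{for all } a \text{ near } 0.$$

*Proof.* Choose $\kappa$ with $\beta^{1-\kappa}e^{C_0\kappa}\le\beta^{1/2}$, and take $\alpha<\kappa h_0/4C_0$. We may suppose that $\zeta=\|\gamma-\tilde\gamma\|_\infty$ is as small as we like in terms of $k$. Other pairs are handled by the weak norm.

Cut both curves into $Ce^{(h_0+\varepsilon)(1-\kappa)k}$ charts at time $(1-\kappa)k$. From then on apply Lemma 2.1(a) every $k_0$ steps, as in the proof of Lemma 2.1(b). Stop the arcs on which the derivative exceeds $\eta$, and continue the others. Altogether this produces at most $Ce^{(1-\kappa)h_0k+3\varepsilon k}$ arcs.

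On an arc stopped at time $t$, the speed of $f^t\gamma$ is at least $\eta$. By area contraction, the normal component of $f^t\tilde\gamma-f^t\gamma$ is at most $C\beta^t\zeta$. After a bounded subdivision, the two images are therefore $C^r$-bounded graphs over a common interval, at distance $C\beta^t\zeta$. The only exceptions are end pieces of length at most $Ce^{C_0k}\zeta$.

By (Y), these graphs give at most $Ce^{(h_0+4\varepsilon)k}$ pairs of charts at time $k$, each pair at distance at most $C\beta^{k/2}\zeta$. The end pieces and the arcs never stopped need no further subdivision. Each contributes at most $C\|\varphi\|(e^{2C_0k}\zeta)^\alpha$. Thus
$$|\varphi(f^k\gamma)-\varphi(f^k\tilde\gamma)|\le Ce^{(h_0+4\varepsilon)k}\big(\beta^{\alpha k/2}+e^{-\kappa h_0k/2}\big)\|\varphi\|\zeta^\alpha .$$
Take $\varepsilon$ small and then $k$ large. ∎

### 3.2. The leading eigenvalue

By [Ka, Yo], $h(a)$ is the supremum of the growth rates of the lengths of smooth curves. So $\mathcal L_0$ has spectral radius $\Lambda\ge e^{h_0}$, and it is quasi-compact by [He]. Put $T=\mathcal L_0/\Lambda$.

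**Lemma 3.3.** *For large $r$, $T^k$ converges to a positive projection of rank one, and $\sup_k|T^k|<\infty$.*

*Proof.* Let $\mathcal E$ be the space of real elements in the span of the eigenvectors with eigenvalue of modulus one. Let $\varphi\in\mathcal E$ be nonzero and nonnegative on all curves. We claim that
$$\inf\{T^j\varphi(\gamma):j\in\mathbb Z,\ \gamma\in\mathcal G\}>0. \tag{3}$$
Otherwise some $\varphi_*$ in the closure of the orbit of $\varphi$ has infimum zero on $\mathcal G$. There are branches of every large length $j$, so the same holds for $T^{-j}\varphi_*$. These elements are dense in the orbit closure. Hence every $T^j\varphi$ has infimum zero on $\mathcal G$.

By (R1), it follows that $T^j\varphi\le Ce^{-\alpha\chi k/4}$ on the image of any graph of $\mathcal G$ by a branch of length at least $k/4$. In Lemma 2.3 there are at most $Ce^{(h_0+\varepsilon)t}$ crossing arcs of time $t$. So for every $\gamma\in\Gamma$,
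$$\varphi(\gamma)\le Cke^{\varepsilon k-\alpha\chi k/4}+Ce^{-ck}\to0 .$$
This contradiction proves (3).

The Krein–Rutman theorem gives such a $\varphi$ with $T\varphi=\varphi$. Let $Y_j$ be the number of charts needed to cut $f^j\gamma$. Fix a large $k$. By (3), a chart containing a crossing arc has $\varphi\ge c_k$. Therefore
$$Y_{j+k}\le C_k\Lambda^j+e^{(h_0-c)k}Y_j,$$
and $Y_j\le C\Lambda^j$. So $|T^j|$ is bounded, and there are no peripheral Jordan blocks. The peripheral projection is a limit of powers of $T$, hence positive. In particular the nonnegative elements span $\mathcal E$.

Let $\varphi_1,\varphi_2\in\mathcal E$ be nonzero and nonnegative. By (3), $\varphi_2\le C\varphi_1$ on all crossing arcs, with $C$ independent of $k$. In Lemma 2.3 take a subcover of multiplicity two and let $k\to\infty$. This gives $\varphi_2\le2C\varphi_1$ on all curves. Every nonzero point of the nonnegative cone of $\mathcal E$ is thus interior to it, which forces $\dim\mathcal E=1$. ∎

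*Proof of Proposition 3.1.* We have verified the hypotheses of the stability theorem of Keller and Liverani [KL]. It gives, for $a$ near $0$,
$$\mathcal L_a^M=\Lambda_a^M\big(\Pi_a+O(e^{-cM})\big).$$
Here $\Pi_a$ has rank one. Both $\Lambda_a$ and $\Pi_a$ are Hölder in $a$, the latter as an operator from the strong to the weak norm. The growth of smooth curves shows that $\Lambda_a=e^{h(a)}$.

Choose $x$ with $\Pi_0|dx|\ne0$, and a smooth closed curve $\gamma$ on which $\Pi_0|dx|$ is positive. Then put $G_{n'}(a)=(T^{n'}\Pi_aT^{n'}|dx|)(\gamma)$. ∎

## 4. Tangencies

In Sect. 4.1 we write the variation of $L_M$ as an integral over tangencies. In Sect. 4.2 we describe the tangencies which matter.

Take $n'=6n/\lambda$, $M\in\{C_*n,\,C_*n+1\}$ with $C_*$ large, and $N=2n'+M$. Proposition 3.1 gives
$$h=\log L_{C_*n+1}-\log L_{C_*n}+O(\delta^3),\qquad L_M=e^{h_0N+o(n)}\ge\delta^{-3}. \tag{4}$$
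Orbits start at $z_0=\gamma(s)$ and are parametrized by $(a,s)$. With $x_N=x(z_N)$, we have $L_M=\int|\partial_sx_N|\,ds$.

### 4.1. The variation of length

For a function $w(a,s)$, put $L[w](a)=\int w\,\partial_sx_N\,ds$. Integration by parts gives
$$L[w]'(a)=\int(\partial_aw\,\partial_sx_N-\partial_sw\,\partial_ax_N)\,ds. \tag{5}$$
So $dL[w]$ is the projection to the $a$-axis of the form $dw\wedge dx_N$.

Call $w$ *admissible* if it is obtained from the values of fixed smooth functions along the orbit by a bounded number of operations of two kinds:

- rational functions of degree $O(n)$, whose coefficients have total size $e^{O(n)}$ and whose denominators are at least $e^{-O(n)}$ where they are used;
- fixed piecewise polynomial cutoffs, of a high order of smoothness.

**Lemma 4.1.** *Let $w$ be admissible, with $|w|\le K_1$ for some $K_1\ge1$. Let $X$ be a set of orbits of size $K_2$, on which $x_N$ lies in an interval of length $\zeta\ge\delta$. Then*
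$$\int_X|dw\wedge dx_N|\le e^{o(n)}K_1K_2\zeta .$$

*Proof.* Cover $X$ by $e^{o(n)}K_2$ charts, and cut them into squares of side $e^{-n/\sqrt r}$. On each square, replace the smooth functions along the orbit by their Taylor polynomials. Since $r\to\infty$, this changes $w$ and $x_N$ superexponentially little in $C^1$. They become semialgebraic functions of complexity $e^{o(n)}$. By Bézout's theorem, the resulting map $(w,x_N)$ takes almost every value at most $e^{o(n)}$ times. The area formula gives the bound. ∎

Let $\operatorname{sg}$ be a cutoff which equals the sign function outside $[-1,1]$. Put $w_0=\operatorname{sg}(\partial_sx_N)$. Then $L_M=L[w_0]+O(1)$, and $L[w_0]$ has variation at most $e^{h_0N+o(n)}$.

### 4.2. Simple orbits

Call an orbit *critical* if one of the following holds:

- $|\partial_sx_N|\le2$;
- the variation of $(a,s)$ with $\dot a=1$ and $\dot x_N=0$ has $\max_t|\dot z_t|\ge\delta^{-1/3}$.

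For a time interval $I$, define
$$\Xi(I)^2=\min\Big\{\sum_{t\in I}|\dot z_t|^2:\ \text{variations over } I \text{ with }\dot a=1\Big\}.$$
This is a ratio of Gram determinants, hence admissible.

Call an orbit *simple at $j$* if $n'/3\le jm\le N-n'/3$ and the following hold.

(S1) With $k_1=C_1m$, both $\sum_{i\le k_1}|Df^i\gamma'|^2$ and $\sum_{i\le k_1}|Df^{-i}(z_N)\partial_y|^2$ are at least $e^{h_0k_1}$.

(S2) The point $z_{im}$ is good whenever $|i-j|\ge C_2$.

(S3) $\Xi([(j-C_4)m,(j+C_4)m])\ge e^{C_3m}$.

The constants $C_1,\dots,C_4$ are large, chosen in this order, and independent of $\theta$. Given (S2), condition (S1) ensures that $\gamma'$ makes an angle $\gtrsim1$ with the contracted direction at $z_0$. Likewise $\partial_y$ makes an angle $\gtrsim1$ with the expanded direction at $z_N$.

**Proposition 4.2.** *There is $c=c(\theta)>0$ with the following property. For every interval of length $\delta$, consider the critical orbits with $x_N$ in this interval which are not simple at any $j$. They have size at most $e^{h_0N-cm}$.*

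*Proof.* Sizes are submultiplicative over time intervals. So we may discard any set whose size is exponentially deficient on one time interval.

*Step 1: a peak.* The first and last $n'$ steps do not depend on $a$. By Lemma 2.2(b), discard the orbits for which some $z_{im}$ there is not good.

If the first part of (S1) fails, Lemma 2.1(b) bounds the size on $[0,k_1]$ by $e^{h_0k_1/2+o(n)}$. The same argument applies backward to the second part, since $z_N$ is $\delta$-close to a fixed vertical line. Discard these orbits too.

A remaining critical orbit has a variation with $\dot z_0$ tangent to $\gamma$ and
$$\max_t|\dot z_t|=1,\qquad|\dot a|,|\dot x_N|\le\delta^{1/3}.$$
Let the maximum be attained at $t_0$. The variation grows exponentially during the first $n'$ steps, so $t_0\ge n'/2$. During the last $n'$ steps it is the sum of an exponentially decaying solution and one of norm $\lesssim\delta^{1/3}$. So $t_0\le N-n'/2$.

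Since $\dot a$ is negligible over $O(m)$ steps, the unit vector $v=\dot z_{t_0}$ satisfies
$$|Df^iv|\le2\qquad\text{for }|i|=O(m).$$

*Step 2: the parameter moves the orbit.* Fix $K$ with $\beta^Ke^{C_0}\le1$. For $k$ a constant multiple of $m$, let $I_k=[t_0-Kk,\,t_0+k]$. We claim that the orbits with $\Xi(I_k)\le e^{h_0k/6}$ can be discarded.

Take a variation bounded by $1$ on $[t_0-Kk,t_0]$. Subtract $\dot a$ times the variation which realizes $\Xi(I_k)$. The result $u_t$ is an orbit of $Df$, bounded by $2e^{h_0k/6}$ on that interval. Area contraction gives
$$|\det(u_{t_0},v)|\le4\beta^{Kk}e^{h_0k/6}.$$
Hence $|u_t|\le Ce^{h_0k/6}$ for $k$ more steps, and the same bound holds for the original variation. By Lemma 2.1(b) with $q=3$, each chart over $[t_0-Kk,t_0]$ yields only $e^{h_0k/2+o(n)}$ charts over $I_k$. This proves the claim.

*Step 3: no second accident.* On a remaining orbit, every chart over $I_k$ satisfies $|da|\le e^{-h_0k/6+o(n)}$. By Lemma 2.1(a), the Bowen ball over $I_k$ confines $a$ to $e^{o(n)}$ intervals of length $e^{-h_0k/6}$.

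Take $k/m$ large. On each such interval, the matrices defining goodness are then essentially independent of $a$. Apply Lemma 2.2(b) at its center, with $\theta/4$ in place of $\theta$. For any double block disjoint from $I_k$, failure of goodness reduces the size by a factor $e^{-cm}$. After discarding these orbits, (S2) holds with $j=t_0/m$.

Finally, Step 2 with $k=6C_3m/h_0$ gives (S3). ∎

Let $\vartheta_j\in[0,1]$ be a product of admissible cutoffs, one for each inequality in (S1)–(S3). We take $\vartheta_j=1$ near the orbits simple at $j$. We take it to be supported where the inequalities hold up to a factor $2$. Each factor is a function of $a$ and of one point $z_t$, with derivatives $\lesssim1$.

Consider an orbit in the support of $\vartheta_j$, at time $jm$. Two surfaces of $(a,z)$-space pass through it:

- the *unstable leaf* $\xi$, swept out by the images of $\gamma$;
- the *stable leaf* $\eta$, on which $x_N$ is constant.

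By (H) they have derivatives $\lesssim1$. They make angles $\gtrsim1$ with the planes $a=\text{const}$.

**Lemma 4.3.** *The leaves $\xi$ and $\eta$ meet at an angle $\gtrsim1$.*

*Proof.* By (H), a unit vector tangent to $\xi$ has norm at most $e^{Cm}$ at all earlier times. A unit vector tangent to $\eta$ has norm at most $e^{Cm}$ at all later times. Each tangent plane contains a vector with $\dot a=1$ and norm at most $e^{Cm}$. Here $C$ does not depend on $C_3$ or $C_4$.

Suppose the angle were less than $e^{-C'm}$, with $C'$ large in terms of $C_4$. Such a vector would then show that $\Xi\le e^{3Cm}$ on the interval in (S3). This is impossible if $C_3>3C$. ∎

## 5. Distribution of multipliers

In this section $f$ is nonlinear and $a\in J_n$ is fixed. Fix a parametrized horizontal curve in a box, with $\|\Phi'\|_{C^1}\lesssim1$. Fix also a block branch $\mathbf w$ and an abscissa in its last box. We consider the block branches $\mathbf u$ of $f_a^k$ which lead from the given curve to $\mathbf w$. The function $\Phi^{\mathbf{uw}}$ and its derivative are evaluated at the fixed abscissa.

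**Proposition 5.1.** *For every $\varepsilon>0$ there is $R$ with the following property. If $\kappa>0$, $k\ge R\kappa n$ and $\theta$ is small, then for every interval $I$ of length $e^{-\kappa n}$,*
$$\#\{\mathbf u:\Phi^{\mathbf{uw}}\in I\}\lesssim|I|^{1-\varepsilon}e^{h_0k}.$$

### 5.1. Non-concentration of distortion

Put $p(\mathbf u)=e^{\lambda|\mathbf w|}(\Phi^{\mathbf{uw}})'$, where $|\mathbf w|$ is the length of $\mathbf w$.

**Lemma 5.2.** *There is $c>0$, independent of $\theta$, with the following property. If $k$ is proportional to $n$ and $\theta$ is small, then $p(\mathbf u)$ lies in a given interval of length $e^{-2\lambda k}$ for $\lesssim e^{(h_0-c)k}$ branches $\mathbf u$.*

*Proof.* *Two loops.* We construct two branches $\mathbf e_0,\mathbf e_1$ from $\mathbf B$ to itself. Both go to $Q$ and stay there for a very long time. The first then returns to $\mathbf B$ by a fixed route. The second follows the homoclinic orbit in the definition of nonlinearity, stays $i$ more periods near $Q$, and returns by the same route.

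Apply both loops to any graph of $\mathcal G$ with bounded distortion. By (2) and nonlinearity, the two resulting functions $\Phi'$ differ by at least $c|\Lambda_Q|^{-i}$. The $C^2$-distance between the two graphs is $o(|\Lambda_Q|^{-i})$, because $Q$ contracts area. Fix $i$ so large that the difference dominates the error term in (2). These loops persist for $a$ near $0$.

*Reduction to regular branches.* By Lemma 2.2(a) and (R2), we may suppose that $\mathbf u$ has returns with positive density in each of $l$ equal parts, where $l$ is large. Fix returns $t_1$ near $k/3$ and $t_2$ near $2k/3$.

As in Lemma 2.3, the curve at time $t_1$ is a graph of $\mathcal G$ with bounded distortion. Symmetrically, the fixed final abscissa pulls back to a vertical curve of $\mathbf B$ at time $t_2$. By (Y) there are $\lesssim e^{h_0(t_1+k-t_2)}$ choices for these two curves, and we fix them.

Formula (2) holds with a uniform constant from any return before $t_2$ up to the end of $\mathbf w$. Indeed, the terms after the last return of $\mathbf u$ sum to $\lesssim\zeta e^{-ck+Ck/l}$.

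Let $\mathcal X$ be the set of middle branches, from $t_1$ to $t_2$, which remain. Each has $c_1k$ well-spaced returns. Their final values of $\Phi'$ all equal one number $p_*$, up to an error much smaller than the inverse of the expansion from $t_1$ to the end.

*Insertion.* Choose $j$ of these returns, and insert a loop at each, from the earliest to the latest. Let $\Lambda_t$ be the expansion from the return $t$ to the end. By (2), when we insert at $t$, one of the two loops gives
$$c\le\Lambda_t\,|\Phi'-p_*|\le C.$$
We use that loop.

By (R1), $\Lambda_s\le Ce^{-\chi(s-t)}\Lambda_t$ for $s\ge t$. So the value of $\Phi'$ for the new branch locates its last insertion up to a bounded error. Delete that loop and repeat. This shows that each new branch arises in at most $C^j$ ways.

The new branches have length at most $t_2-t_1+Cj$. Therefore
$$\#\mathcal X\cdot\binom{c_1k}{j}\le C^je^{h_0(t_2-t_1)+o(n)} .$$
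Taking $j=c_1k/2C$ gains a factor $2^{-j}$. ∎

### 5.2. Proof of Proposition 5.1

We use Bourgain's theorem [Bo], in the form for distinct measures given in [OSS].

> For every $s>0$ there are $l\in\mathbb N$ and $\varepsilon_1>0$ such that the following holds for large $\omega$. Let $\nu_1,\dots,\nu_l$ be probability measures on $[-1,1]$ with $\nu_i(I)\le|I|^s$ whenever $\omega^{-1}\le|I|\le\omega^{-\varepsilon_1}$. Then $\big|\int e^{i\omega x_1\cdots x_l}\,d\nu_1\cdots d\nu_l\big|\le\omega^{-\varepsilon_1}$.

Cut $[0,k]$ at the multiples of $\kappa_0n$ and fix the boxes at the cuts. There are $\lesssim1$ choices. The branches then form a product of finite sets. Give a piece of length $j$ the mass $e^{-h_0j}$, so that each factor has total mass $\lesssim1$.

Lengths below are rounded to multiples of $\kappa_0n$. This costs factors $e^{C\kappa_0n}$, which are harmless because $\kappa_0$ is chosen after all the exponents and before $\theta$.

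By (H), freezing a stretch of length $j$ *decouples* $\Phi$. Up to an error $\lesssim e^{-\lambda j/2}$, it becomes a function of the earlier pieces plus a function of the later ones.

*Step 1: a mixed difference.* Consider a stretch $\mathbf u\mathbf w_0\mathbf w_1\mathbf v$, with everything else frozen. Let $\mathbf u,\mathbf w_0,\mathbf v$ have length $j$, and let $\mathbf w_1$ have length $j_1\ge Cj$. Define $p(\mathbf u)$ at the end of $\mathbf w_0$. Let $q(\mathbf v)$ be $e^{\lambda j_1}$ times the abscissa of the orbit there.

The difference $\Phi(\mathbf u,\mathbf v)-\Phi(\mathbf u',\mathbf v)$ can be evaluated at the end of $\mathbf w_1$, with an error $\lesssim e^{-\sigma(j+j_1)}$. Integrate (2) for the branch $\mathbf w_1$ and two curves at distance $\lesssim e^{-\sigma j}$. For the alternating sum over $\{\mathbf u,\mathbf u'\}\times\{\mathbf v,\mathbf v'\}$ we obtain
$$\square\Phi=e^{-\lambda(j+j_1)}\big[(p(\mathbf u)-p(\mathbf u'))(q(\mathbf v)-q(\mathbf v'))+\mathrm{err}\big],\qquad|\mathrm{err}|\lesssim e^{-c_2j}. \tag{6}$$
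Both $p$ and $q$ give mass $\lesssim\zeta^c$ to intervals of length $\zeta\ge e^{-cj}$. For $p$ this is Lemma 5.2, applied to a final part of $\mathbf u$. For $q$ it follows from (H).

*Step 2: a first bound.* By the Cauchy–Schwarz inequality, applied twice, the fourth power of the mass of $\{\Phi\in I\}$ is $\lesssim$ the mass of $\{|\square\Phi|\le2|I|\}$. Apply (6) with $j$ a small multiple of $\log(1/|I|)$. We obtain a fixed $s>0$ such that
$$\operatorname{mass}\{\Phi\in I\}\lesssim|I|^{2s} \tag{7}$$
on any stretch of length at least $C\log(1/|I|)$.

*Step 3: Fourier decay.* Let $\log\omega$ be proportional to $n$, and let $l$ be given by Bourgain's theorem. Let $\mathbf w_1$ consist of $l$ free pieces of length $Cj$, separated and flanked by frozen pieces of length at least $Cj$. Take $j=c\log\omega$. Adjust one frozen piece so that
$$\omega e^{-\lambda(j+j_1)}=e^{c_2j/2}.$$

Vary the free pieces. By decoupling, this multiplies $q(\mathbf v)-q(\mathbf v')$ by $x_1\cdots x_l$, within the error allowed in (6). Here $x_i=\pm e^{-\varphi_i}$, where $\varphi_i$ is the change in $\Phi$ due to the $i$-th piece.

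By (7), the normalized laws of the $x_i$ satisfy Bourgain's hypothesis after a rescaling by $e^{Cm}$. The exception is when one of their masses is a negative power of $\omega$, and then the bound below is trivial. Outside a set of mass $\lesssim\omega^{-c}$, the product in (6) for the reference pieces has modulus at least $e^{-c_2j/4}$. Two applications of the Cauchy–Schwarz inequality now give
$$\Big|\int e^{i\omega\Phi}\Big|^4\lesssim\int e^{i\omega\square\Phi}\lesssim\omega^{-c}$$
on any stretch of length $C\log\omega$.

*Step 4: conclusion.* Let $|I|^{-\varepsilon}\le\omega\le|I|^{-1}$. If $R$ is large, $[0,k]$ contains $C/\varepsilon$ such stretches, separated by frozen ones of length $C\kappa n$. They decouple up to an error $|I|^3$. So the law $\nu$ of $\Phi$ satisfies $|\hat\nu(\omega)|\lesssim|I|$ in this range. Finally,
$$\nu(I)\le C|I|\int_{|\omega|\le1/|I|}|\hat\nu|\lesssim|I|^{1-\varepsilon}.\qquad∎$$

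## 6. Proof of the theorem

Part (a) is proved in Sect. 6.1. In Sect. 6.2 we reduce part (b) to an estimate for two families of leaves. This estimate is proved in Sects. 6.3 and 6.4.

### 6.1. Dimension less than one

The form $dw_0\wedge dx_N$ is supported where $|\partial_sx_N|\le1$. Take such an orbit which is simple at $j$. We have $|\partial_sz_{jm}|\gtrsim\delta^{-2}$. So the unit vector of $T\xi$ with $\dot a=0$ lies within a distance $\lesssim\delta^2$ of $T\eta$. By Lemma 4.3, a unit vector of the line $T\xi\cap T\eta$ has $|\dot a|\lesssim\delta^2$.

Consider a variation with $\dot a=1$ and norm at most $\delta^{-1}$ at time $jm$. It is at distance at least $1/2$ from this line. Hence it is at distance $\gtrsim1$ from $T\xi$ or from $T\eta$. By (H), it grows backward at rate $\sigma$ or forward at rate $\lambda$. Therefore
$$\Xi([jm-n/\sigma,\ jm+n/\lambda])\gtrsim\delta^{-1}.$$

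Over this interval, all orbits are covered by $\delta^{-d}e^{o(n)}$ charts. At the orbits under consideration these charts satisfy $|da|\lesssim\delta$. By Lemma 2.1(a), the corresponding parameters lie in a set $P_n$ covered by $\lesssim\delta^{-d}$ intervals of length $\delta$. Choose $\theta$ so that this number is at most $\delta^{-d'}$.

By (5), Lemma 4.1 and Proposition 4.2, the variation of $L[w_0]$ outside $P_n$ is at most $\delta^ce^{h_0N}$. Divide $J$ into intervals of length $\delta$. By (4), after decreasing $c$, the oscillations of $h$ on the intervals disjoint from $P_n$ sum to at most $\delta^c$.

Let $P$ be the set of points which, for infinitely many $n$, lie in an interval meeting $P_n$. Then $\dim_HP\le d'$, and $h(J\setminus P)$ has measure zero.

The intervals on which $h$ oscillates by more than $\delta^{1+c/2}$, together with their neighbors, have total length $O(\delta^{c/2}+\delta^{1-d'})$. By the Borel–Cantelli lemma, almost every $a$ satisfies
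$$h(a')-h(a)=O(|a'-a|^{1+c/2}).$$
This proves (a).

### 6.2. Dimension greater than one: reduction

Put
$$c_0=\frac{\lambda}{2\sigma},\qquad\kappa_1=\frac{c_0}4,\qquad\varepsilon=\frac{d-1}{10}.$$
Choose $\kappa_2\ll(d-1)\kappa_1$, small enough for Proposition 5.1. Set
$$\varrho=\delta^{\kappa_2},\qquad\tau\asymp\delta^{1+2\kappa_1}\varrho .$$
Every small $\tau$ has this form for some $n$. Write $\Delta^2g(a)=g(a+\tau)-2g(a)+g(a-\tau)$. We shall prove
$$\|\Delta^2L_M\|_{L^1}\le\tau\delta^ce^{h_0N}. \tag{8}$$

This suffices. By Proposition 3.1, the increments of $\log L_M$ over a step $\tau$ are uniformly $O(\delta^c)$. By Sect. 4.1, their $L^1$ norm is at most $\tau e^{o(n)}$. So (8), (4) and Taylor's formula for the logarithm give
$$\|\Delta^2h\|_{L^1(J)}\le\tau^{1+c}\qquad\text{for all small }\tau .$$
Thus $h'$ lies locally in the Besov space $B^c_{1,\infty}$, which embeds in $L^p$ for $p<1/(1-c)$. This is (b).

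*The remainder.* Let $\Theta=\prod_j(1-\vartheta_j)$ and $w=w_0\Theta$. Where $\partial_sx_N\ne0$, let $\dot w$ be the derivative of $w$ along the variation with $\dot a=1$ and $\dot x_N=0$. The integrand in (5) equals $\dot w\,\partial_sx_N$.

Let $\psi$ be an admissible cutoff with these properties:

- $\psi=1$ where $|\partial_sx_N|\ge2$ and $|\dot w|\le\delta^{-1/2}$;
- $\psi=0$ where $|\partial_sx_N|\le1$ or $|\dot w|\ge2\delta^{-1/2}$.

Then $L[w]'$ is the sum of $L[\psi\dot w]$ and the projection of $(1-\psi)\,dw\wedge dx_N$. The first term has variation at most $\delta^{-1/2}e^{h_0N+o(n)}$, by Lemma 4.1. The second form is supported on critical orbits which are not simple. Its mass is therefore at most $e^{h_0N-cm+o(n)}$. Hence $L[w]$ satisfies (8).

*The main terms.* The function $1-\Theta$ is a signed sum of a bounded number of products $W$ of the $\vartheta_j$. Fix such a product, containing $\vartheta_j$. It remains to estimate
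$$\int W|\partial_sx_N|\,ds=\int dx\sum_{s:\,x_N=x}W .$$

From now on, times are counted from $jm$. Insert smooth partitions of unity at the times $-n/\sigma$, $0$, $n/\lambda$ and $(1+2\kappa_1)n/\lambda$. Their elements are supported in small balls of radius $\approx1$. This gives $\lesssim1$ terms, and we absorb the bumps into $W$.

In the ball at time $0$, define two measures on leaves:

- $U$ is $e^{-h_0jm}$ times the counting measure on the unstable leaves;
- $S$ is $e^{-h_0(N-jm)}$ times the measure $|dx_N|$ on the stable leaves.

Our term, divided by $e^{h_0N}$, equals $\iint\mathcal N_{\xi\eta}(a)\,dU\,dS$. Here $\mathcal N_{\xi\eta}(a)$ is the sum of $W$ over the points of $\xi\cap\eta$ with parameter $a$.

Group the unstable leaves into *families* according to their branch during the previous $n/\sigma$ steps. Group the stable leaves according to their branch during the next $n/\lambda$ steps. Leaves of one family are at $C^1$-distance $\lesssim\delta$, and there are $\lesssim\delta^{-d}$ pairs of families.

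By (H), nearby leaves of a family share a correspondingly longer branch. The length bound (Y) applies to the remaining steps. So, within a family,
$$U(\text{leaves within }\zeta\text{ of a given one})\lesssim\zeta^{d_s},\qquad S(\text{leaves within }\zeta\text{ of a given one})\lesssim\zeta^{d_u} \tag{9}$$
for $\zeta\ge\delta^2$. A family is covered by $\lesssim(\delta/\zeta)^{d_s}$, respectively $\lesssim(\delta/\zeta)^{d_u}$, such sets.

It is enough to prove, for each pair of families and with $c$ independent of $\theta$,
$$\Big\|\Delta^2\iint\mathcal N_{\xi\eta}\,dU\,dS\Big\|_{L^1}\lesssim\tau\delta^{d+c}. \tag{10}$$

### 6.3. Linearization

Choose coordinates $(a,u,v)$ in which the leaves are graphs $v=\xi(a,u)$ and $v=\eta(a,u)$. By Lemma 4.3, the gradient of $\xi-\eta$ has norm $\gtrsim1$, unless the pair contributes nothing. We take the ball so small that this gradient is nearly constant on a much larger ball.

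If its $u$-component dominates, then $\mathcal N_{\xi\eta}$ has $C^2$ norm $\lesssim1$, and (10) is clear. Otherwise $\xi\cap\eta$ is a graph $a=\ell(u)$, and
$$\mathcal N_{\xi\eta}(a)=\mathcal N[\ell,w](a):=\sum_{\ell(u)=a}w(u).$$
The functions $\ell$ and $w$ have $C^{r_1}$ norm $\lesssim1$, where $r_1$ is a large fixed integer. Such functions are $\delta^2$-close in $C^1$ to polynomials of degree $\lesssim\mathsf D:=\delta^{-3/r_1}$. Fixed powers of $\mathsf D$ are harmless, because $r_1$ is chosen after $\kappa_1$ and $\kappa_2$.

**Lemma 6.1.** *Let $\ell,\tilde\ell,w,\tilde w$ be such functions, restricted to a subinterval. Suppose that $|\ell-\tilde\ell|\le\zeta_1$ and $|w-\tilde w|\le\zeta_2$ there, with $\zeta_1,\zeta_2\ge\delta^2$. Then*
$$\big\|\Delta^2(\mathcal N[\ell,w]-\mathcal N[\tilde\ell,\tilde w])\big\|_{L^1}\lesssim\mathsf D(\zeta_1+\tau\zeta_2).$$

*Proof.* To change $\ell$, write the weight as a superposition of indicator functions of intervals. Consider an interval on which the polynomial approximating $\ell$ is increasing. The signed number of solutions of $\ell=a$ depends only on the two end values. The unsigned number differs from it, in $L^1$, by twice the negative variation of $\ell$. This is $O(\delta^2)$, so we may replace $\ell$ and $\tilde\ell$ by polynomials.

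On an interval where both polynomials are monotone, the two counts are indicator functions which differ by $O(\zeta_1)$ in $L^1$. Finally, replace the weights by polynomials, at a cost $\lesssim\delta^2$ in $L^1$. Then $\mathcal N[\ell,w-\tilde w]$ has variation $\lesssim\mathsf D\zeta_2$. ∎

*Windows.* Fix a reference pair $\xi_0,\eta_0$. Let $\ell_0$ be the polynomial approximating its function $\ell$. The $\delta^{1/2}$-neighborhood of $\ell_0(\{|\ell_0'|\le\delta^{1/2}\})$ is covered by $\lesssim\mathsf D$ *windows* of length $\delta^{1/2}$. Outside them every pair has $|\ell'|\ge\delta^{1/2}/2$, so
$$\int|\mathcal N''|\,da\le\int|(w'/\ell')'|\,du\lesssim\delta^{-1}.$$
The contribution $\tau^2/\delta$ is acceptable for (10).

Now fix a window with center $a_*$. Label the leaves by
$$Y=\delta^{-1}(\xi-\xi_0)(a_*,0),\qquad X=\delta^{-1}(\eta-\eta_0)(a_*,0).$$

At time $-n/2\sigma$, the leaves $\xi$ and $\xi_0$ are at $C^1$-distance $\lesssim\delta^{1/2}$. The relevant arc there has length $\lesssim\delta^{c_0}$. So their difference is constant on this arc, and over the window, up to an error $\lesssim\delta^{1/2+c_0}$. The remaining steps multiply the difference by a function depending only on $\xi_0$, with relative error $\lesssim\delta^{1/2}$. The same argument applies to $\eta$ at time $n/2\lambda$.

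The factors of $W$ between these two times are nearly independent of the leaves. The other factors are nearly constant along each leaf. Hence, for $a$ in the doubled window,
$$|\ell-\ell_0-\delta(AX+BY)|\lesssim\delta^{1+c_0},\qquad|w-w_*\omega_\xi\omega_\eta|\lesssim\delta^{c_0}. \tag{11}$$
Here $A,B,w_*$ are polynomials in $u$ of degree $\lesssim\mathsf D$, with $|A|\approx|B|\approx1$. The numbers $\omega_\xi,\omega_\eta\in[0,1]$ are the products of the distant factors, evaluated at $(a_*,0)$.

By Lemma 6.1 we may neglect the errors in (11). We absorb $\omega_\xi,\omega_\eta$ into $U,S$, and divide $U\times S$ by $\delta^d$. By superposition, we may take $w_*$ to be the indicator function of an interval.

*Cells.* Divide the $(X,Y)$-plane into *cells* of side $\delta^{\kappa_1}$. By (9), each has mass $\lesssim\delta^{d\kappa_1}$. Let $\ell_1$ be the function $\ell$ at the center of a cell, and put
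$$Z=\{u:\ |\ell_1'|\le2\delta^{1+\kappa_1}(|A'|+|B'|)\}.$$
The set $Z$ has $\lesssim\mathsf D$ components. On each complementary interval, $\ell$ is monotone for all $(X,Y)$ in the doubled cell.

Fix $u$ with $(A',B')\ne0$. The cells for which $u\in Z$ lie along a line, so there are $\lesssim\delta^{-\kappa_1}$ of them. Thus
$$\sum_{\text{cells}}\text{mass}\cdot\int_Z(|A'|+|B'|)\,du\lesssim\delta^{(d-1)\kappa_1}. \tag{12}$$

*Subcells.* Split $U$ into pieces $U'$ supported on intervals of length $\delta^{2\kappa_1}$. Split $S$ into pieces $S'$ according to the branch up to time $(1+2\kappa_1)n/\lambda$. These pieces have diameter $\lesssim\delta^{2\kappa_1}$. Assign each product $U'\times S'$ to a cell which it meets.

On such a product, expand $\ell$ around the center. On each component of $Z$, replace $A$ and $B$ in the linear term by constants. By (12) and Lemma 6.1, the total error is
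$$\lesssim\mathsf D^C\delta^{1+2\kappa_1+(d-1)\kappa_1},$$
which is acceptable. On an interval complementary to $Z$, the count is a difference of two step functions, located at the end values of $\ell$.

So on $U'\times S'$, the function $\mathcal N$ becomes a sum of $\lesssim\mathsf D$ terms
$$\mathcal N_i\big(a-\delta(A_iX+B_iY)\big),\qquad\operatorname{Var}\mathcal N_i\lesssim\mathsf D .$$
The constants $A_i,B_i$ have modulus $\approx1$. They depend on the cell, but not on $U'$ or $S'$.

### 6.4. Smoothness of the convolutions

Rescale $U'$ and $S'$ by $\delta^{-2\kappa_1}$, and normalize their masses so that (9) keeps its form. Let $\pi$ be the image of $U'\times S'$ under $A_iX+B_iY$. Put
$$k_\varrho=\varrho^{-1}\big(1_{[-\varrho,0]}-1_{[0,\varrho]}\big).$$
We have $\Delta^2g=\tau\,(dg*k_\tau)$ for any $g$ of bounded variation. So (10) will follow if we show
$$\sum_{S'}\delta^{d_u\kappa_1}\|k_\varrho*\pi\|_{L^1}^2\lesssim\varrho^{(d-1)/2}. \tag{13}$$
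The sum runs over the $\lesssim\delta^{-d_u\kappa_1}$ pieces $S'$ of one cell. The bounded factor in the choice of $\tau$ plays no role.

Up to $\lesssim1$ choices, these pieces differ only in their branch between the times $(1+\kappa_1)n/\lambda$ and $(1+2\kappa_1)n/\lambda$. Cut this interval into thirds. On one of the first two thirds a single map, $f_{a_*}$ or $f$, is iterated. Let the branch $\mathbf u$ on that third vary, and freeze the rest.

Let $t_*$ be the midpoint of the last third. By (H), the following statements hold up to errors $\delta^{c\kappa_1}\le\varrho^6$:

- after time $t_*$, the image of the segment $\{a=a_*,\,u=0\}$ does not depend on $\mathbf u$, and neither does the weighted measure $|dx_N|$ on it;
- the map from time $0$ to time $t_*$ is affine on the support of $S'$;
- the factors of $W$ before time $t_*$ are constant on that support.

Therefore there is one measure $S_0$, satisfying (9), such that
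$$|\hat S'(\omega)|\lesssim|\hat S_0(e^{-\Phi(\mathbf u)}\omega)|+\varrho^2\qquad\text{for }|\omega|\lesssim\varrho^{-3}.$$
Here $\Phi(\mathbf u)=O(m)$ is the logarithm of the expansion, minus a constant.

From (9) we have, for $1\le R\lesssim\varrho^{-3}$,
$$\int_{|\omega|\le R}|\hat S_0|^2\lesssim R^{1-d_u},\qquad\int_{|\omega|\le R}|\hat U'|^2\lesssim R^{1-d_s}.$$
Apply Proposition 5.1 to intervals of length $\varrho^5$. It bounds the sum over $\mathbf u$ by an integral over $\Phi$, with a loss $\varrho^{-5\varepsilon}$. Summing over the frozen parts, we get
$$\sum_{S'}\delta^{d_u\kappa_1}|\hat S'(\omega)|^2\lesssim\varrho^{-5\varepsilon}\big((1+|\omega|)^{-d_u}+\varrho^2\big).$$

The measure $\pi$ has support of length $\lesssim1$. Hence, by the Cauchy–Schwarz inequality and Plancherel's theorem,
$$\|k_\varrho*\pi\|_{L^1}^2\lesssim\int\min\big(\varrho|\omega|,(\varrho|\omega|)^{-1}\big)^2\,|\hat U'(B_i\omega)|^2\,|\hat S'(A_i\omega)|^2\,d\omega .$$
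The frequencies above $\varrho^{-3}$ contribute $\lesssim\varrho$. Sum over dyadic ranges $|\omega|\sim R$ of the others. Since $1<d<2$, the left side of (13) is
$$\lesssim\varrho^{-5\varepsilon}\Big(\varrho+\sum_R\min\big(\varrho R,(\varrho R)^{-1}\big)^2R^{1-d}\Big)\lesssim\varrho^{d-1-5\varepsilon}=\varrho^{(d-1)/2}.$$
This proves (13), and hence (10). Choosing $r_1$ large and then $\theta$ small gives (8), and completes the proof of the theorem. ∎

## Appendix: the Hénon map

We verify the hypotheses of part (b) for $f=f_{a^*}$.

*The disc.* Let $\psi:\mathbb R\to(-3,3)$ be a smooth map which is the identity on $[-2,2]$, with $0<\psi'\le1$ everywhere and $\psi'\le1/100$ on $x\le-5$. For $a$ near $2$, the map $(x,y)\mapsto f_a(\psi(x),y)$ embeds $[-20,20]\times[-1,1]$ in its interior and contracts area. Points with $|x|\ge2$ converge to a sink. So this map has the same entropy as $f_a$.

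*Condition* (M). By [ST, Proposition 3.1], the non-wandering set of $f$ is a factor of the full 2-shift. The factor map is one-to-one except over the orbit of the tangency point $\zeta_0$. So $\mu$ is unique, and it is the image of the uniform Bernoulli measure.

*Nonlinearity.* The tangency is quadratic, and its orbit is the only orbit of tangency [BS, CLR]. It lies on $W^s(Q)$, where $Q$ is the fixed point near $(-1,0)$, and on the unstable manifold of a fixed point $P'$. By the coding, $Q$ is homoclinically related to $P'$ and to $\mu$.

Modify the remote past of $\zeta_0$. This gives transverse homoclinic points of $Q$ which converge to $\zeta_0$ and have the same future itinerary. By the inclination lemma, their unstable arcs converge in $C^2$ to that of $\zeta_0$. Their linearizing parametrizations, normalized to unit speed, have bounded distortion.

After a fixed number $j$ of iterates these points lie on $W^s_{\rm loc}(Q)$. Along the sequence, $x_j'$ tends to $0$ while $x_j''$ stays away from $0$. Later iterates change $x_j''/x_j'$ by a bounded amount, as computed in Sect. 1. So the limit is nonzero for points close enough to $\zeta_0$, and $f$ is nonlinear.

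*Dimension.* The point $\zeta_0$ has abscissa $O(\sqrt b)$, and $f^2\zeta_0\in W^s_{\rm loc}(Q)$. Hence $1-a^*$ is within $O(\sqrt b)$ of the negative fixed point of $x\mapsto1-a^*x^2$. It follows that $a^*=2+O(\sqrt b)$.

Put $\eta=b^{1/4}$ and $t=|1-x^2|$, and use the norm
$$\|(u,v)\|=(t+\eta)^{-1/2}|u|+|v| .$$
At the image point, $t$ becomes $4x^2t+O(\eta^2)$. In this norm, on the non-wandering set,
$$\|Df\|\le2(1+O(\eta))\Big(\frac{4x^2(t+\eta)}{4x^2t+\eta}\Big)^{1/2}+O(\eta).$$
The right side is at most $5$ everywhere, and at most $2+O(\eta^{1/2})$ where $t\ge\eta^{1/2}$.

If $t<\eta^{1/2}$, the next $c\log(1/b)$ symbols are those of $Q$. This event has $\mu$-measure $O(b^c)$. Hence $\lambda\le\log2+O(b^c)$. Since $\sigma=\lambda+\log(1/b)$, we obtain
$$d\ge1-O(b^c)+\frac{\log2}{\log(5/b)}>1$$
for small $b$.

Part (b) now gives absolute continuity near $a^*$. By [BS, Theorem 1], $\int_a^{a^*}h'=\log2-h(a)>0$ for $a<a^*$ near $a^*$. This proves the corollary. ∎
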